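\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[british]{babel}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}

\title{Optimal connectivity for linkages and rooted subdivisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine asymptotically the connectivity needed to join $k$ prescribed pairs of vertices by disjoint paths. We show that a $(2+o(1))k$-connected graph is $k$-linked as soon as it has a subgraph of minimum degree $(3+o(1))k$, and neither constant can be lowered. In particular,
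\begin{itemize}
\item every $(3+o(1))k$-connected graph is $k$-linked, which matches the lower bound $3k-2$ and improves the bound $10k$ of Thomas and Wollan;
\item a $(3+o(1))m$-connected graph contains a subdivision of \emph{every} $m$-edge graph without isolated vertices, with branch vertices in \emph{any} prescribed positions;
\item every $(2+o(1))k$-connected graph with $n$ vertices and $(3+o(1))kn$ edges is $k$-linked.
\end{itemize}
\end{abstract}

\section{Introduction}

A basic question of extremal graph theory asks how dense a graph must be to contain a subdivision of a given graph $H$. Mader~\cite{Mader} proved that some constant average degree is enough. Bollob\'as and Thomason~\cite{BT98} and Koml\'os and Szemer\'edi~\cite{KS} showed that the right order for $H=K_t$ is $t^2$. For sparse $H$ one can hope for sharp constants. Haslegrave, Kim and Liu~\cite{HKL} proved that average degree $(1+o(1))|H|$ suffices when $H$ is bipartite, has bounded degree and has small separators. For such graphs the only obstruction is a lack of space.

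In these results the branch vertices may be placed anywhere. This paper concerns the \emph{rooted} problem, in which they are given in advance. Its central case is that of a matching. A graph with at least $2k$ vertices is \emph{$k$-linked} if, for any distinct vertices $s_1,t_1,\dots,s_k,t_k$, it contains $k$ disjoint paths, the $i$th of which joins $s_i$ to $t_i$. Set
\[f(k):=\min\{c:\ \text{every $c$-connected graph is $k$-linked}\}.\]
Bounds on $f$ give bounds for rooted subdivisions of all graphs. They also bear on the unrooted problem: the argument in~\cite{BT98} is a linkage argument.

Jung~\cite{Jung} and Larman and Mani~\cite{LM} proved in 1970 that $f(k)$ is finite, with an exponential bound. Work of Robertson and Seymour~\cite{RS}, combined with the extremal function for clique minors, gives $f(k)=O(k\sqrt{\log k})$. Bollob\'as and Thomason~\cite{BT96} obtained the first linear bound, $22k$. This was lowered to $12k$ by Kawarabayashi, Kostochka and Yu~\cite{KKY} and to $10k$ by Thomas and Wollan~\cite{TW}, which is the best bound known to us.

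In the other direction, Thomassen~\cite{Th} conjectured that $f(k)=2k+2$. Connectivity $2k+3$ does suffice for very large graphs of bounded treewidth~\cite{FKMPW}, but in general space is again an obstruction. Remove $k$ disjoint edges from $K_{3k-1}$. The resulting graph is $(3k-3)$-connected, and linking the $k$ non-adjacent pairs would require $k$ further vertices where only $k-1$ exist. Hence $f(k)\ge 3k-2$.

\subsection{Main result}
We show that this example is asymptotically extremal. Moreover, the full $3k$ is needed only as a degree condition, and only in some part of the graph.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $k_0$ such that the following holds for all $k\ge k_0$. If $G$ is $(2+\eps)k$-connected and has a subgraph of minimum degree at least $(3+\eps)k$, then $G$ is $k$-linked.
\end{theorem}

The constant $3$ is optimal by the example above. So is the constant $2$. Take two arbitrarily large cliques sharing $2k-2$ vertices, place $k-1$ pairs on the shared vertices, and place the last pair on opposite sides.

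As in~\cite{HKL}, the proof treats large expanders and dense graphs by different methods. In the dense case we use linear programming duality and the nibble in place of the regularity lemma.

\medskip
\noindent\textbf{Organisation.} Section~\ref{sec:app} derives the consequences listed in the abstract. Section~\ref{sec:prelim} collects tools and defines our main structure. Section~\ref{sec:outline} reduces Theorem~\ref{thm:main} to three lemmas, which are proved in Sections~\ref{sec:link}--\ref{sec:find}. Section~\ref{sec:rmk} lists some open problems.

\section{Applications}\label{sec:app}

\subsection{The linkage function}
\begin{problem}
What is the least $c$ such that $f(k)\le(c+o(1))k$?
\end{problem}
The results above place $c$ between $3$ and $10$. The minimum degree of a graph is at least its connectivity, so Theorem~\ref{thm:main} gives the answer.
\begin{cor}
$f(k)=(3+o(1))k$.
\end{cor}

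\subsection{Rooted subdivisions of arbitrary graphs}
A graph $G$ is \emph{$H$-linked} if every injection $V(H)\to V(G)$ is the placement of the branch vertices of some $H$-subdivision in $G$.

\begin{cor}\label{cor:H}
Let $\eps>0$, let $m$ be sufficiently large, and let $H$ be a graph with $m$ edges and no isolated vertices. Every $(2+\eps)m$-connected graph $G$ with a subgraph of minimum degree at least $(3+\eps)m$ is $H$-linked.
\end{cor}
\begin{proof}
Identify $V(H)$ with its image. For each $x\in V(H)$ add $d_H(x)-1$ new copies of $x$, each joined to $N_G(x)$. This preserves both hypotheses. Pair up the $2m$ copies, originals included, according to $E(H)$, and apply Theorem~\ref{thm:main}. Identifying the copies of each vertex gives the subdivision.
\end{proof}
No separability, bipartiteness or degree bound is assumed of $H$. Matchings show that the constants are the best possible in terms of $m$.

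\subsection{Edge density}
Thomas and Wollan~\cite{TW} deduced their bound from the fact that $2k$-connected graphs with $n$ vertices and $5kn$ edges are $k$-linked. A graph with $dn$ edges has a subgraph of minimum degree at least $d$, so we obtain the following.
\begin{cor}\label{cor:dens}
For $\eps>0$ and sufficiently large $k$, every $(2+\eps)k$-connected graph with $n$ vertices and at least $(3+\eps)kn$ edges is $k$-linked.
\end{cor}

\section{Preliminaries}\label{sec:prelim}

We write $a\ll b$ if $a$ is sufficiently small in terms of $b$. Throughout the proof we fix constants
\[0<1/k\ll\lambda\ll\beta\ll1/M\ll\gamma\ll\eta\le1/100\qquad\text{and}\qquad\kappa:=\eta^6.\]

\subsection{Graph notation}
We write $d_Y(v)$ for the number of neighbours of $v$ in $Y$, and $e(P,Q)$ for the number of edges between disjoint sets $P$ and $Q$. The set $N(S)$ is the union of the neighbourhoods of the vertices of $S$, so it may meet $S$. For a function $g$ on vertices, $g(Y):=\sum_{v\in Y}g(v)$. A \emph{separation} of a vertex set $Z$ is any partition $(P,T,Q)$ of $Z$. Parts may be empty, and edges between $P$ and $Q$ are allowed.

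\subsection{Tools}
Besides the max-flow min-cut theorem and linear programming duality, we use four known results.

\begin{theorem}[Bollob\'as and Thomason~\cite{BT96}]\label{thm:BT}
A $2k$-connected graph that has a minor $H$ with $2\delta(H)\ge|H|+4k-2$ is $k$-linked.
\end{theorem}

\begin{theorem}[Alon, Seymour and Thomas~\cite{AST}]\label{thm:AST}
Every $n$-vertex graph with no $K_m$-minor has a separation with $e(P,Q)=0$, $|P|,|Q|\le2n/3$ and $|T|\le m^{3/2}n^{1/2}$.
\end{theorem}

\begin{theorem}[Kahn~\cite{Kahn}]\label{thm:Kahn}
For all $r$ and $\lambda>0$ there is $\alpha>0$ with the following property. Let $w$ be a fractional matching in a hypergraph whose edges have size at most $r$. Suppose that, for any two distinct vertices, the edges containing both have total weight at most $\alpha$. Then there is a matching of size at least $(1-\lambda)\sum_ew(e)$.
\end{theorem}

The last result combines the negative correlation property of swap rounding~\cite{CVZ} with the tail bounds of~\cite{PS}.

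\begin{theorem}\label{thm:CVZ}
Let $p$ lie in the base polytope of a matroid on $Z$. There is a random base $E$ such that
$\mathbb P\bigl(\bigl||E\cap Y|-p(Y)\bigr|\ge t\bigr)\le2\exp(-2t^2/|Z|)$ for all $Y\subseteq Z$ and $t>0$.
\end{theorem}

\subsection{Harbours}
We will move the terminals into the following structure and link them there. For $z\in Z$ and $P\subseteq Z$ put
\[J(z,P):=\{v\in Z:\ v\text{ is adjacent to }z,\text{ or }d_P(v)\ge\beta k\}.\]

\begin{defin}\label{def:harbour}
A \emph{harbour} is a triple $(Z,E,A)$ of vertex sets, in which the \emph{entries} $E$ and the \emph{hubs} $A$ are disjoint subsets of $Z$ and the following hold.
\begin{enumerate}[label={\bfseries H\arabic*}]
\item\label{H1} $|Z|\le Mk$, $|E|=2k$ and $|A|\ge k/2$.
\item\label{H2} If $z\in A$, $P\subseteq Z\sm E$ and $J=J(z,P)$ does not contain $E$, then
\[|J\sm(P\cup E)|\ge(1+\eta/2)|E\sm J|+\kappa k.\]
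\item\label{H3} Either $|A|\ge k/\gamma$, or $|Z\sm(A\cup E)|\le4\eta k$ and $d_Z(z)\ge(3+9\eta)k$ for all $z\in A$.
\end{enumerate}
\end{defin}

\section{Outline of the proof}\label{sec:outline}

Call a graph $H$ \emph{rich} if $2\delta(H)\ge|H|+4k$. The proof rests on three lemmas. Lemma~\ref{lem:exp} is used only in the proof of Lemma~\ref{lem:find}.

\begin{lemma}\label{lem:link}
Let $(Z,E,A)$ be a harbour in $G$, and let $E=\{s_1,t_1,\dots,s_k,t_k\}$. Then $G[Z]$ contains $k$ disjoint paths, the $i$th joining $s_i$ to $t_i$.
\end{lemma}

\begin{lemma}\label{lem:exp}
Let $G$ have $n=xk$ vertices, where $x\ge M$, and let $\phi=x^{-0.02}$. Suppose that every separation of $V(G)$ with $|P|,|Q|\ge\sqrt x\,k$ satisfies
\begin{equation}\label{eq:exp}
|T|+\frac{e(P,Q)}{\eta k}\ge\phi\min\{|P|,|Q|\}.
\end{equation}
Then $G$ has a rich minor.
\end{lemma}

\begin{lemma}\label{lem:find}
Let $G$ be a $(2+10\eta)k$-connected graph with no rich minor, and suppose that $\delta(G[V_0])\ge(3+10\eta)k$ for some non-empty $V_0\subseteq V(G)$. For every set $X$ of $2k$ vertices there are a harbour $(Z,E,A)$ and $2k$ disjoint paths from $X$ to $E$, each meeting $Z$ only in its last vertex.
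\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eta=\min\{\eps/10,1/100\}$. If $G$ has a rich minor, apply Theorem~\ref{thm:BT}. Otherwise apply Lemma~\ref{lem:find} to the set $X$ of terminals. The paths transfer the pairing of $X$ to a pairing of $E$, and Lemma~\ref{lem:link} completes the linkage.
\end{proof}

\subsection{Linking in a harbour}
By duality, a fractional linkage exists if for every assignment of lengths to the vertices, the $k$ pairs can be joined by walks whose lengths sum to at most the total length assigned. We send every walk through a hub $z$ of nearly minimum length and grow a ball around $z$, as in the region-growing arguments of~\cite{GVY}. Condition~\ref{H2} shows that the boundary of the ball pays for the $2k$ half-walks. It remains to pay for $k$ visits to $z$ itself. This is negligible if there are many hubs. Otherwise the $k$ spare neighbours of $z$ pay for it, and this is the source of the constant $3$.

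\subsection{Minors in large expanders}
Lemma~\ref{lem:exp} is proved by choosing branch sets one at a time, each with a large neighbourhood and each meeting most earlier neighbourhoods. The method comes from Plotkin, Rao and Smith~\cite{PRS} and Krivelevich and Nenadov~\cite{KN}.

\subsection{Finding a harbour}
Moving the terminals across small separations is a standard step~\cite{RS,BT96,TW}. We need a robust form of it, since a cut crossed only by a matching is an obstacle to the nibble. We therefore charge a cut for its edges as well as its vertices, in the spirit of the robust expanders of~\cite{HKL}, and move the terminals fractionally into a minimal region. If this region is large, an extremal choice like that of~\cite{KS} and Lemma~\ref{lem:exp} give a subregion with $O(k)$ vertices and a comparatively tiny boundary. Finally we round the fractional positions of the terminals.

\section{Linking in a harbour}\label{sec:link}
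In this section we prove Lemma~\ref{lem:link}.

\subsection{A reserve}
Let $U\subseteq Z\sm E$ with $|U|<\kappa k$. Choose a hub $z\notin U$, and let $P$ be the vertex set of its component in $G[Z\sm(E\cup U)]$. Then $J(z,P)\sm(P\cup E)\subseteq U$, so \ref{H2} gives $E\subseteq J(z,P)$. Thus every entry has a neighbour in $P$. By Menger's theorem, for each $i$ there are at least $\kappa k$ disjoint paths from $N(s_i)$ to $N(t_i)$ in $G[Z\sm E]$. At least half of them have at most $L:=2M/\kappa$ vertices.

Put each vertex of $Z\sm E$ into $W_0$ independently with probability $\pi:=\kappa/(2M)$. By Chernoff's bound, some outcome has $|W_0|\le\kappa k$ and contains at least $\kappa\pi^Lk/4$ of these short paths for every $i$. As $\lambda\ll1/M$, any $3\lambda Mk$ of the pairs can be linked greedily through $W_0$. It therefore suffices to link all but $3\lambda Mk$ pairs through $W:=Z\sm(E\cup W_0)$.

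\subsection{A fractional linkage}
An \emph{$i$-route} is a sequence $u_1,\dots,u_r$ in $W$, with $1\le r\le1/\lambda$, such that $s_iu_1\dots u_rt_i$ is a walk. Routes with different indices $i$ are regarded as distinct. Let $\mathcal D$ be the polytope of non-negative weightings of routes in which
\begin{itemize}
\item for each $i$, the $i$-routes have total weight at most $1$;
\item each route with $r$ terms has weight at most $r(\beta k)^{-r}$.
\end{itemize}
The \emph{load} of a vertex is the total weight of routes through it, counted with multiplicity.

\begin{claim}\label{cl:frac}
Some $w\in\mathcal D$ has all loads at most $1$ and total weight at least $k-2\lambda|Z|$.
\end{claim}
\begin{poc}
Let $\ell:W\to[0,\infty)$ and $\Lambda:=\ell(W)$. For a route $\rho$, let $\ell(\rho)$ be the sum of $\ell$ over its terms. By duality it suffices to find, for each such $\ell$, a weighting $w\in\mathcal D$ with
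\begin{equation}\label{eq:dual}
\sum_\rho w(\rho)\bigl(1-\ell(\rho)\bigr)\ge k-\Lambda-2\lambda|Z|.
\end{equation}
Put $\ell'=\ell+\lambda$. Let $A_0$ consist of the $\lceil\gamma k\rceil$ hubs in $W$ with the smallest values of $\ell$, and fix $z\in A_0$.

Define $D:W\cup E\to[0,\infty]$ as follows. If $v$ is adjacent to $z$, then $D(v)=0$. Otherwise $D(v)$ is the least $r$ such that $v$ has at least $\beta k$ neighbours $u\in W$ with $D(u)+\ell'(u)\le r$, or $\infty$ if there is no such $r$. Since $\ell'\ge\lambda$, this defines $D$ by recursion on its value, as in Dijkstra's algorithm. For $r\ge0$ let
\begin{gather*}
P_r=\{u\in W:D(u)+\ell'(u)\le r\},\qquad T_r=\{u\in W:D(u)\le r<D(u)+\ell'(u)\},\\
E_r=\{v\in E:D(v)>r\}.
\end{gather*}
For $J=J(z,P_r)$ we have $E\sm J=E_r$ and $J\sm(P_r\cup E)\subseteq T_r\cup W_0$. So \ref{H2} gives
\begin{equation}\label{eq:sweep}
|T_r|\ge(1+\eta/2)|E_r|\qquad\text{for all }r\ge0.
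\end{equation}
Also $\int_0^\infty|T_r|\,dr\le\Lambda+\lambda|Z|$ and $\int_0^\infty|E_r|\,dr=D(E)$. We show that
\begin{equation}\label{eq:hub}
D(E)+k\ell(z)\le\Lambda+\lambda|Z|.
\end{equation}
If $|A|\ge k/\gamma$, then $k\ell(z)\le2\gamma\Lambda$ by the choice of $A_0$, and \eqref{eq:hub} follows by integrating \eqref{eq:sweep}. Otherwise the second alternative in \ref{H3} holds. For $r<\ell(z)$ we have $P_r\subseteq A_0\cup(W\sm A)$, so $|P_r|\le5\eta k$. Every neighbour of $z$ in $Z$ lies in $T_r\cup P_r\cup W_0\cup(E\sm E_r)$. Hence
\[|T_r|\ge(3+9\eta)k-5\eta k-\kappa k-(2k-|E_r|)\ge|E_r|+k.\]
Integrating this for $r<\ell(z)$, and \eqref{eq:sweep} for larger $r$, gives \eqref{eq:hub}.

Let $q_i=D(s_i)+D(t_i)+\ell'(z)$, so that $\sum_iq_i\le\Lambda+2\lambda|Z|$. For each $i$ with $q_i<1$ we generate a random $i$-route. Start at $s_i$. From a vertex $v$ not adjacent to $z$, move to a uniformly random neighbour $u\in W$ with $D(u)+\ell'(u)\le D(v)$; there are at least $\beta k$ choices. From a neighbour of $z$, move to $z$ and stop. Do the same independently from $t_i$, and join the two walks at $z$. The resulting sequence has $\ell'$-length at most $q_i<1$, so it has fewer than $1/\lambda$ terms.

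Now choose $z\in A_0$ uniformly at random, and let $w(\rho)$ be the probability that $\rho$ is generated. A route with $r$ terms has at most $r$ possible positions for $z$, and $|A_0|\ge\beta k$, so $w\in\mathcal D$. For each $z$ we have $\sum_{i:q_i<1}(1-q_i)\ge k-\sum_iq_i$, and \eqref{eq:dual} follows.
\end{poc}

\subsection{Rounding}
Form a hypergraph on $\{1,\dots,k\}\cup W$ in which each $i$-route gives an edge consisting of $i$ and the terms of the route. The weighting from Claim~\ref{cl:frac} gives a fractional matching. The weight through an index and a vertex is at most
\[\sum_{r\le1/\lambda}r|Z|^{r-1}\cdot r(\beta k)^{-r}=O(1/k),\]
and the weight through two distinct vertices is at most $k\sum_{r\le1/\lambda}r^2|Z|^{r-2}\cdot r(\beta k)^{-r}=O(1/k)$. The implied constants depend only on $\lambda,\beta,M$. Theorem~\ref{thm:Kahn} gives a matching of size at least $k-3\lambda Mk$. Its routes are disjoint, and each contains the interior of a path joining its pair. This proves Lemma~\ref{lem:link}.\qed

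\section{Rich minors in large expanders}\label{sec:exp}
In this section we prove Lemma~\ref{lem:exp}. Let $m=10k$. If $x\ge k^{2.2}$, then $m^{3/2}n^{1/2}<\phi n/4$, and \eqref{eq:exp} with Theorem~\ref{thm:AST} gives a $K_m$-minor, which is rich. So assume $x<k^{2.2}$. Put $\Delta=\phi\eta k/2$.

\begin{claim}\label{cl:deg}
If a separation has $e(P,Q)=0$, $|T|\le\phi n/10$ and $|P|\ge n/2$, then some $v\in P$ has $d_P(v)\ge\Delta$.
\end{claim}
\begin{poc}
Take $P_1\subseteq P$ of size $\lceil n/4\rceil$ and apply \eqref{eq:exp} to $(P_1,T,V(G)\sm(P_1\cup T))$. This gives $e(P_1,P\sm P_1)\ge\eta k(\phi|P_1|-\phi n/10)\ge\Delta|P_1|$.
\end{poc}

\begin{claim}\label{cl:ball}
If $|U|\le\phi^3n/10$, then $G-U$ has a connected subgraph of radius at most $\phi^{-4}$ that contains all but at most $\phi^2n$ vertices of $G$.
\end{claim}
\begin{poc}
Start with the separation $(V(G)\sm U,U,\varnothing)$. While $|Q|\le\phi^2n/5$, do the following. Take $v$ as in Claim~\ref{cl:deg}, and let $B_r$ be the ball of radius $r$ around $v$ in $G[P]$. Take the least $r\ge1$ with $|B_{r+1}|\le(1+\phi^3/10)|B_r|$. Since $|B_1|\ge\Delta$ and $n/\Delta=2x/(\phi\eta)$, we have $r\le\phi^{-4}$. Move $B_r$ to $Q$ and $B_{r+1}\sm B_r$ to $T$.

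Throughout, $e(P,Q)=0$ and $|T|\le\phi^3n/5$, so Claim~\ref{cl:deg} does apply at each step. When the process stops, $|Q|>\phi^2n/5$, and \eqref{eq:exp} forces $|P|\le\phi^2n/5$. Hence the last ball is as required.
\end{poc}

Let $\nu=\lceil x^{0.55}k\rceil$ and $\mu=\lceil100m\nu/(\phi n)\rceil$. As $x<k^{2.2}$, we have $m\nu\ge\phi n$, so $\mu\le200m\nu/(\phi n)$. We construct disjoint connected sets $V_1,\dots,V_m$ and sets $N_j\subseteq N(V_j)$ such that
\begin{itemize}
\item $|V_j|\le x^{0.7}$ and $|N_j|=\nu$;
\item no vertex lies in more than $\mu$ of the sets $N_j$;
\item $V_j$ meets $N_i$ for all but at most $m/1000$ indices $i<j$.
\end{itemize}

Suppose this has been done for the indices below $j$. Apply Claim~\ref{cl:ball} with $U=\bigcup_{i<j}V_i$, and let $B$ be the vertex set obtained. Then $\sum_{i<j}|N_i\sm B|\le\mu\phi^2n\le200\phi m\nu$, so all but $400\phi m$ indices $i<j$ have $|N_i\cap B|\ge\nu/2$. A sample of $\lceil x^{0.6}\rceil$ independent uniform vertices of $B$ misses any such $N_i$ with probability at most $\exp(-x^{0.15}/2)$. Select a sample that meets all but $m/1000$ of the sets $N_i$.

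Next we build $N_j$, starting from the empty set. Let $T$ consist of $V(G)\sm B$, the vertices lying in $\mu$ earlier sets $N_i$, and the current $N_j$. Then $|T|\le\phi^2n+\phi n/100+\nu\le\phi n/10$. By Claim~\ref{cl:deg} with $Q=\varnothing$, some vertex of $B$ has at least $\Delta$ neighbours outside $T$. Select it and add those neighbours to $N_j$, stopping when $|N_j|=\nu$. This takes at most $\nu/\Delta+1\le x^{0.6}$ steps. Join all selected vertices to a centre of $G[B]$ by shortest paths, and let $V_j$ be the union. Then $|V_j|\le4x^{0.6}\phi^{-4}\le x^{0.7}$, as required.

Contracting the sets $V_j$ gives a minor with $m$ vertices and at most $m^2/1000$ non-edges. At most $m/50$ of its vertices have $m/10$ or more non-neighbours. Deleting these leaves a graph $H$ with $|H|\ge9.8k$ and $\delta(H)\ge|H|-1-k$, which is rich.\qed

\section{Finding a harbour}\label{sec:find}
In this section we prove Lemma~\ref{lem:find}.

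\subsection{Moving the terminals fractionally}
Form $X^+$ by adding $\lceil\eta k\rceil$ arbitrary vertices to $X$. Define the \emph{capacity} $c(v)$ to be $1+\eta$ on $X$ and $1$ elsewhere. Put $F:=c(X^+)$, so that $(2+3\eta)k\le F\le(2+4\eta)k$.

A \emph{feed} of a set $Y$ is a non-negative weighting of the paths in $G$ that start in $X^+$ and meet $Y$ exactly in their last vertex, such that the weight through each vertex $v$ is at most $c(v)$. Its \emph{entry vector} assigns to $v\in Y$ the weight of the paths ending at $v$. A feed is \emph{full} if its total weight is $F$. In a full feed each $v\in X^+$ starts paths of total weight $c(v)$ and lies on no other path of positive weight.

\begin{claim}\label{cl:top}
If $|Y|\ge2.5k$, then the entry vector of any feed of $Y$ is pointwise at most that of some full feed.
\end{claim}
\begin{poc}
A set $T$ meeting all $X^+$--$Y$ paths contains $X^+$, contains $Y$, or disconnects $G$. In each case $c(T)\ge F$, so the maximum flow has value $F$. Augmenting a flow never decreases the flow on an arc into the sink.
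\end{poc}

Call $Y\subseteq V_0$ \emph{tied} if $|Y|\ge2.5k$ and $Y$ has a full feed whose entry vector is at least
\[\min\{c(v),\ d_{V_0\sm Y}(v)/(\eta k)\}\qquad\text{at every }v\in Y.\]
The set $V_0$ is tied by Claim~\ref{cl:top}. Let $R$ be a minimal tied set, and let $\sigma$ be the entry vector of a feed witnessing this. For $v\in Y\subseteq R$ define
\[b_Y(v):=\min\Bigl\{c(v),\ \sigma(v)+\frac{d_{R\sm Y}(v)}{\eta k}\Bigr\}\qquad\text{and}\qquad h(Y):=b_Y(Y).\]
Then $b_R=\sigma$, $h(R)=F$, and $b_Y=c$ on $X^+\cap Y$. Moreover,
\begin{equation}\label{eq:b}
b_Y(v)\ge\min\{c(v),\ d_{V_0\sm Y}(v)/(\eta k)\}.
\end{equation}

\begin{claim}\label{cl:h}
Every $Y\subseteq R$ with $|Y|\ge2.5k$ satisfies $h(Y)\ge F$ and has a full feed with entry vector at most $b_Y$.
\end{claim}
\begin{poc}
Consider the network with two nodes $v^-,v^+$ for each $v\in R$ and the following arcs: from the source to $v^-$ with capacity $\sigma(v)$; from $v^-$ to $v^+$ with capacity $c(v)$; from $u^+$ to $v^-$ with capacity $1/(\eta k)$, for each edge $uv$ with $u\in R\sm Y$; and from $v^+$ to the sink with infinite capacity, for $v\in Y$.

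Given a finite cut, let $Y'\supseteq Y$ be the set of $v$ with $v^+$ on the sink side. Each $v\in Y'$ contributes at least $b_{Y'}(v)$ to the cut, whichever side contains $v^-$. So there is a flow of value at least $\min\{h(Y'):Y\subseteq Y'\subseteq R\}$. Extend its paths backwards along the feed of $R$. This gives a feed of $Y$ of the same total weight, with entry vector at most $b_Y$.

It remains to prove $h(Y)\ge F$. Choose $Y$ with $|Y|\ge2.5k$ to minimise $h$. The feed just constructed then has entry vector exactly $b_Y$. By \eqref{eq:b} and Claim~\ref{cl:top}, $Y$ is tied. Hence $Y=R$ and $h(Y)=F$.
\end{poc}

The \emph{order} of a separation $(P,T,Q)$ of $Z\subseteq R$ is $\omega:=c(T)+e(P,Q)/(\eta k)$. Directly from the definitions,
\begin{equation}\label{eq:ord}
h(P\cup T)\le b_Z(P)+\omega.
\end{equation}
Call $v\in Z$ \emph{inner} if $b_Z(v)<c(v)$. An inner vertex is not in $X^+$, and by \eqref{eq:b} it satisfies $d_Z(v)\ge(3+9\eta)k$. As $|R|>F$, the set $R$ has an inner vertex, and so $|R|>3k$.

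\subsection{A region with $O(k)$ vertices}
\begin{claim}\label{cl:region}
There is $Z\subseteq R$ with $3k<|Z|\le Mk$ such that $h(Z\sm\{v\})\ge h(Z)-1/2$ for all $v\in Z$, and one of the following holds.
\begin{itemize}
\item \emph{Small case:} $Z=R$.
\item \emph{Large case:} for some $y\ge3/\gamma$ we have $h(Z)\le e^{-y^3}|Z|$, and every separation of $Z$ with $\omega\le3k$ and $|P|\ge yk$ satisfies $h(P\cup T)\ge h(Z)-\gamma k$.
\end{itemize}
\end{claim}
\begin{poc}
Let $y_0=3/\gamma$, $y_{j+1}=200\exp(y_j^3)$, $q=\lceil100/\gamma\rceil$ and $\xi=\exp(-y_q^3)/2$. These depend only on $\gamma$, so $M$ is large in terms of $1/\xi$. If $|R|<y_qk$, take $Z=R$ and use Claim~\ref{cl:h}.

Otherwise let $\psi(t)=50k+\xi k(t/k)^{0.99}$. Take a minimal $Z_1\subseteq R$ with $|Z_1|\ge y_qk$ and $h(Z_1)\le\psi(|Z_1|)$; the set $R$ is a candidate. Consider a separation of $Z_1$ with $y_qk\le|P|\le|Q|$. By \eqref{eq:ord} applied to both sides, minimality and concavity,
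\[2\omega\ge\psi(|P|)+\psi(|Z_1|-|P|)-\psi(|Z_1|)\ge50k+(2-2^{0.99})\,\xi k(|P|/k)^{0.99}.\]
Thus
\begin{equation}\label{eq:Z1}
\omega\ge25k+\xi k(|P|/k)^{0.99}/200.
\end{equation}
If $|Z_1|\ge Mk$, then \eqref{eq:Z1} and $c\le2$ show that $G[Z_1]$ satisfies the hypothesis of Lemma~\ref{lem:exp}. But $G$ has no rich minor, so $|Z_1|<Mk$.

Suppose $h(Z_1)>100k$. Then $h(Z_1)\le2\xi|Z_1|$, and in particular $|Z_1|\ge50k/\xi$. Take $Z=Z_1$ and $y=y_q$. By minimality, removing any $t\le yk$ vertices decreases $h$ by at most $\xi t$. This gives the condition on single vertices. If $\omega\le3k$ and $|P|\ge yk$, then $|Q|<yk$ by \eqref{eq:Z1}, so $h(P\cup T)\ge h(Z)-\xi yk\ge h(Z)-\gamma k$.

Suppose instead that $h(Z_1)\le100k$. Let $h_j=\min\{h(Y):Y\subseteq Z_1,\ |Y|\ge y_jk\}$. Since $0\le h_0\le\dots\le h_q\le100k$, some $j<q$ has $h_{j+1}-h_j\le\gamma k$. Start with a set attaining $h_{j+1}$, and repeatedly delete any vertex whose deletion decreases $h$ by more than $1/2$. At most $200k$ vertices are deleted. The final set $Z$ has $h(Z)\le h_{j+1}\le100k$ and $|Z|\ge100\exp(y_j^3)k$. It satisfies the claim with $y=y_j$.
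\end{poc}

Fix this $Z$, and write $b=b_Z$. From now on separations and neighbourhoods are taken within $Z$. Let $\tau\le b$ be the entry vector of a full feed of $Z$, given by Claim~\ref{cl:h}. In the small case $\tau=b$, as both have sum $F$. In the large case $|Z|\ge2e^{y^3}k$, as $h(Z)\ge F$.

By \eqref{eq:ord}, the inequality
\begin{equation}\label{eq:far}
\omega\ge b(T\cup Q)-\gamma k
\end{equation}
holds in the small case whenever $|P\cup T|\ge2.5k$. It holds in the large case whenever $\omega\le3k$ and $|P|\ge yk$.

Deleting a vertex $v$ from $Z$ increases $b$ only at the inner neighbours of $v$, and by at most $1/(\eta k)$ at each. If $v$ is not inner then $b(v)\ge1$, so Claim~\ref{cl:region} shows that $v$ has at least $\eta k/2$ inner neighbours. In particular, every vertex of $Z$ has at least $\eta k/2$ neighbours in $Z\sm X$.

\subsection{Connectivity and hubs}
The next claim is the reason for enlarging $X$ to $X^+$.

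\begin{claim}\label{cl:conn}
Every separation with $|P|,|Q|\ge\eta^2k/4$ satisfies $|T\sm X|+e(P,Q)/(\eta k)\ge\eta^3k$.
\end{claim}
\begin{poc}
Write $\omega_0$ for the left-hand side, and suppose $\omega_0<\eta^3k$. Then $e(P,Q)<\eta^4k^2$, so some $v\in P$ has $d_Q(v)\le4\eta^2k$. If $v$ is not inner, then $P$ contains at least $\eta k/4$ inner neighbours of $v$, and one of them has at most $4\eta^3k$ neighbours in $Q$. Either way some inner vertex has at most $4\eta^2k$ neighbours in $Q$, so $|P\cup T|\ge3k$. Likewise $|Q\cup T|\ge3k$.

Assume $|P|\ge|Q|$. We have $\omega=c(T\cap X)+\omega_0\le3k$, so \eqref{eq:far} applies in both cases. As $b=c$ on $X$, it gives $b(Q)\le\omega_0+\gamma k$. Now Claim~\ref{cl:h} and \eqref{eq:ord} yield
\[(2+3\eta)k\le h(Q\cup T)\le b(Q)+\omega\le2\omega_0+\gamma k+2(1+\eta)k,\]
a contradiction.
\end{poc}

\begin{claim}\label{cl:hubs}
There is a set $A'$ of inner vertices such that, whenever $z\in A'$ and a separation has $d_Q(z)=0$,
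\begin{equation}\label{eq:good}
\omega+\tau(P)\ge F-5\gamma k.
\end{equation}
In the small case $A'$ consists of all inner vertices, and in the large case $|A'|\ge|Z|/2$.
\end{claim}
\begin{poc}
In the small case $|P\cup T|\ge d_Z(z)\ge3k$ and $\tau=b$, so \eqref{eq:good} follows from Claim~\ref{cl:h} and \eqref{eq:ord}.

In the large case we choose vertices far from the boundary of $Z$. Let $L=\{v\in Z:d_Z(v)\le3yk\}$, and define
\[B_0=\{v\in Z:b(v)\ge\gamma/y\},\qquad B_{i+1}=B_i\cup\{v\in Z:d_{B_i\cap L}(v)\ge\gamma\eta k/y\}.\]
Then $|B_0|\le y^2h(Z)$ and $|B_{i+1}|\le(1+3y^2/(\gamma\eta))|B_i|\le y^5|B_i|$. Let $m=\lceil y/\gamma\rceil\le y^2$. Let $A'$ consist of the vertices outside $B_0$ with at most $k/2$ neighbours in $B_m\cap L$. These are inner, and
\[|Z\sm A'|\le(1+6y)|B_m|\le(1+6y)\,y^{5y^2+2}e^{-y^3}|Z|\le|Z|/2.\]

Let $z\in A'$ and $d_Q(z)=0$. We may assume $\omega\le3k$. If $|P|\ge yk$, then \eqref{eq:good} follows from \eqref{eq:far} and $\tau\le b$. So let $|P|<yk$. Then $|P\cup T|\le2yk$, and each vertex of $P\sm L$ has at least $yk$ neighbours in $Q$. Since $e(P,Q)\le3\eta k^2$, we get $|P\sm L|\le\gamma k$.

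Choose $i<m$ with $|P\cap(B_{i+1}\sm B_i)|\le\gamma k$. Move $P\cap L\cap B_i$ to $Q$, and move $P\sm L$ and $P\cap(B_{i+1}\sm B_i)$ to $T$. Call the new separation $(P',T',Q')$. The capacity of the middle part has grown by at most $3\gamma k$. As $P'$ avoids $B_{i+1}$, the number of crossing edges has grown by at most $\gamma\eta k^2$. As $P'$ avoids $B_0$, we have $b(P')\le\gamma k$. Finally, $|P'\cup T'|\ge d_Z(z)-k/2\ge2.5k$. Claim~\ref{cl:h} and \eqref{eq:ord} now give $F\le h(P'\cup T')\le\omega+5\gamma k$.
\end{poc}

\subsection{Choosing the entries}
Consider systems of disjoint paths that start in $X$ and meet $Z$ exactly in their last vertices. Their sets of last vertices are the independent sets of a matroid on $Z$ (see~\cite{Perfect}).

Take the feed defining $\tau$, keep the paths starting in $X$, and divide their weights by $1+\eta$. Let $p$ be the resulting entry vector. This flow has value $2k$ and puts weight at most $1$ on each vertex. By integrality of flows, the matroid has rank $2k$ and $p$ lies in its base polytope. We have $p=1$ on $X\cap Z$, $p\le1/(1+\eta)$ on $Z\sm X$, and
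\begin{equation}\label{eq:p}
\tau\ge(1+\eta)p,\qquad c-\tau\le1-p.
\end{equation}

Let $a=\beta^{-1/3}$. Let $\mathcal Y$ consist of $Z\sm A'$ and all sets $N(S)\cap N(S')$ and $Z\sm N(S)$, where $S,S'\subseteq Z$ have size at most $7Ma^2$. The size of $\mathcal Y$ is polynomial in $k$. By Theorem~\ref{thm:CVZ} there is a base $E$ with
\begin{equation}\label{eq:conc}
\bigl||E\cap Y|-p(Y)\bigr|\le\gamma k\qquad\text{for all }Y\in\mathcal Y.
\end{equation}
In particular,
\begin{equation}\label{eq:left}
|Y\sm E|\ge0.9\eta|Y\sm X|-\gamma k\qquad\text{for all }Y\in\mathcal Y.
\end{equation}
Since $E$ is a base, the paths required by Lemma~\ref{lem:find} exist. Put $A=A'\sm E$. We verify that $(Z,E,A)$ is a harbour.

In the large case $|A|\ge|Z|/2-2k\ge k/\gamma$. In the small case every $v\in Z\sm A'$ has $\tau(v)\ge1$, so
\[1-p(v)\le\eta p(v)+\bigl(\tau(v)-(1+\eta)p(v)\bigr).\]
The right-hand side is non-negative and sums over $Z$ to $2\eta k+\lceil\eta k\rceil$. By \eqref{eq:conc} we get $|Z\sm(A\cup E)|\le4\eta k$, and then $|A|\ge k/2$. This proves \ref{H1} and \ref{H3}.

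For \ref{H2}, let $z\in A$ and $P\subseteq Z\sm E$. Put $J=J(z,P)$ and $T=J\sm(P\cup E)$, and suppose that some entry $x$ lies outside $J$. We approximate these sets by members of $\mathcal Y$. Put each vertex of $P$ into $S$ independently with probability $a^2/k$, and let
\[J^*=N(S\cup\{z\}),\qquad Q^*=Z\sm J^*.\]
Then put each vertex of $Q^*$ into $S'$ independently with probability $a/k$, and let
\[T^*=J^*\cap N(S'),\qquad P^*=J^*\sm T^*.\]
A vertex outside $J$ is not adjacent to $z$ and has fewer than $\beta k$ neighbours in $P$. Hence $\mathbb E|J^*\sm J|\le|Z|/a$. Using $d(1-q)^d\le1/q$, we also obtain
\[\mathbb E\sum_{v\in Q^*}d_P(v)\le\frac{|Z|k}{a^2},\qquad\mathbb E|P\cap N(S')|\le\frac{|Z|}a,\qquad\mathbb E\,e(P^*,Q^*)\le\frac{|Z|k}a,\]
where the second bound follows from the first. Moreover $\mathbb E|S|,\mathbb E|S'|\le Ma^2$. By Markov's inequality, some outcome has $|S|,|S'|\le6Ma^2$ and
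\[|J^*\sm J|\le\gamma k,\qquad|P\cap N(S')|\le\gamma k,\qquad e(P^*,Q^*)\le\gamma\eta k^2.\]
For this outcome $T^*,Q^*\in\mathcal Y$, and
\begin{equation}\label{eq:approx}
|T^*\sm E|\le|T|+2\gamma k,\qquad|E\cap Q^*|\ge|E\sm J|-\gamma k.
\end{equation}

As $z$ has no neighbour in $Q^*$, Claim~\ref{cl:hubs} applies to $(P^*,T^*,Q^*)$. Since $\tau(Z)=F$, it gives $c(T^*)-\tau(T^*)\ge\tau(Q^*)-6\gamma k$. Combining this with \eqref{eq:p}, \eqref{eq:conc} and \eqref{eq:approx}, we get
\begin{equation}\label{eq:one}
|T|\ge(1+\eta)|E\sm J|-12\gamma k.
\end{equation}

We also claim that
\begin{equation}\label{eq:two}
|T|\ge\eta^4k/4.
\end{equation}
Suppose not. Then \eqref{eq:left} and \eqref{eq:approx} give $|T^*\sm X|\le\eta^3k/2$. The hub $z$ has at least $k$ neighbours outside $E$, all in $J^*$, so $|P^*|\ge k/2$. By \eqref{eq:left} with $Y=N(x)$, the entry $x$ has at least $0.45\eta^2k-\gamma k$ neighbours outside $E$. Fewer than $\beta k$ of them lie in $P$, and at most $|T|+\gamma k$ of the others lie in $J^*$. Hence $|Q^*|\ge\eta^2k/4$. So $(P^*,T^*,Q^*)$ contradicts Claim~\ref{cl:conn}, which proves \eqref{eq:two}.

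Adding $1-\eta/4$ times \eqref{eq:one} to $\eta/4$ times \eqref{eq:two} gives
\[|T|\ge(1+\eta/2)|E\sm J|+(\eta^5/16-12\gamma)k\ge(1+\eta/2)|E\sm J|+\kappa k.\]
This is \ref{H2}. The proof of Lemma~\ref{lem:find}, and with it that of Theorem~\ref{thm:main}, is complete.\qed

\section{Concluding remarks}\label{sec:rmk}

\subsection{Exact bounds}
Our proof needs $k$ to be very large in terms of $\eps$, and it gives no exact values.
\begin{problem}
Is $f(k)=3k-2$ for all sufficiently large $k$? Can $(2+\eps)k$ be replaced by $2k$ in Theorem~\ref{thm:main}?
\end{problem}
We do not claim that the constant $3$ in Corollary~\ref{cor:dens} is optimal. Thomas and Wollan~\cite{TW} conjectured that about $2kn$ edges suffice in a $2k$-connected graph.

\subsection{Other rooted subdivisions}
Corollary~\ref{cor:H} is tight for matchings. For a general graph $H$, the space obstruction is a clique on $|H|+e(H)-1$ vertices with a copy of $H$ removed.
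\begin{problem}
Is every $(1+o(1))(|H|+e(H))$-connected graph $H$-linked?
\end{problem}
For $H=K_t$ this would be a rooted form of the bound $(1/2+o(1))t^2$ of Koml\'os and Szemer\'edi~\cite{KS}. Our results do not determine the leading constant in the unrooted problem for $K_t$, which is conjectured to be $9/64$; see~\cite{Mont}.

\end{document}
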